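\documentclass{article}
\usepackage{amssymb,amsmath,amsfonts}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ve}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title{Sharp dispersive estimates for Schr\"odinger equations with
potentials that are rough in time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We consider the linear Schr\"odinger equation in $d\ge3$ space
dimensions with a real potential that need not decay, converge or be
continuous in time. We show that all small potentials in a weighted H\"older
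class preserve the $L^1\to L^\infty$ decay of the free flow if and only if the
class has more than $(d-2)/2$ spatial derivatives and decay faster than
$|x|^{-(d+2)/2}$. The positive part follows from a scale invariant theorem,
which is also sharp. For compactly supported potentials in three dimensions,
H\"older continuity in time can replace spatial regularity, and the threshold
exponent is $1/4$. Explicit potentials violate the estimate at each endpoint.
In particular the Fourier condition in time of Rodnianski and Schlag cannot
simply be dropped. For large potentials above the thresholds, the estimate
holds exactly when every solution spends a finite time in every ball. The
proof rests on a bound for the ratio between the perturbed and the free
fundamental solution in a dilation invariant Besov space.
\end{abstract}

\section{Introduction}

This paper is about the decay of solutions of the Schr\"odinger equation with
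a real, time dependent potential in $d\ge3$ space dimensions:
\begin{align}
i\partial_tu(t,x)&=[-\Delta_x+V(t,x)]u,\qquad t\in\R,\quad x\in\R^d,
\label{eq}\\
u(s,x)&=f(x).\label{ic}
\end{align}
Writing $u(t)=U(t,s)f$, we ask for which potentials the free estimate
\begin{equation}\label{disp}
\|U(t,s)f\|_\infty\le C|t-s|^{-d/2}\|f\|_1,\qquad t\ne s,\quad
f\in L^1\cap L^2,
\end{equation}
survives. Equation \eqref{eq} describes a particle among moving or
fluctuating scatterers. It also appears when a nonlinear dispersive equation
is linearized about a non-stationary solution, where one has little control
on the time dependence of $V$.

For static potentials the study of \eqref{disp} goes back to Journ\'e, Soffer
and Sogge \cite{JSS}, see the survey \cite{Sch}. For $d=3$ no smoothness is
needed and decay faster than $|x|^{-2}$ is enough, under the usual spectral
conditions \cite{BG}. For $d\ge4$ Goldberg and Visan \cite{GV} found
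counterexamples with fewer than $(d-3)/2$ derivatives. Positive results at or
just above this regularity are in \cite{CCV1,EG}, and decay faster than
$|x|^{-(d+1)/2}$ is expected to suffice \cite{CCV2}.

For time dependent potentials the basic result is that of Rodnianski and
Schlag \cite{RS}. They proved \eqref{disp} for $d=3$ when
\begin{equation}\label{rs}
\sup_t\|V(t)\|_{3/2}+\sup_y\int_{\R^3}\int_\R
\frac{|{\cal F}_tV(\omega,x)|}{|x-y|}\,d\omega\,dx
\end{equation}
is small. Here $V$ has to be the Fourier transform in time of a finite
measure. This allows smooth quasi-periodic dependence, but excludes many
smooth bounded functions of $t$. Even locally in time, H\"older continuity
guarantees it only for exponents above $1/2$. Their theorem leaves open
whether a condition in time is needed at all, and what happens for $d\ge4$.

A second group of results asks instead for an integrable Fourier transform in
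space, which on the H\"older scale costs more than $d/2$ derivatives. It
includes \cite{Je} for potentials integrable in time, \cite{RSS} for charge
transfer models, \cite{KM} for the linearization about a moving family of
nonlinear bound states, and \cite{SW} for high frequencies. Potentials that
decay in time are studied in \cite{DPV,NS}. Local decay or Strichartz
estimates for periodic and for moving potentials are in \cite{GJY,Go,Be,BS}.

Here we find the exact thresholds, see Corollary \ref{co:main}. Without any
regularity in time, one needs more than $(d-2)/2$ derivatives and decay faster
than $|x|^{-(d+2)/2}$. This is one derivative less than the spatial Fourier
condition requires. Both exponents are one half larger than those expected
for static potentials. The reason is that a time dependent potential can
cancel the phase of the fundamental solution at every instant, see Theorem
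\ref{th:counter}. For $d=3$ and compact support, the alternative to half a
derivative in space is a quarter of a derivative in time. To our knowledge
none of these thresholds was known.

The main difficulty is that the Duhamel iteration contains the non-integrable
singularities $\tau^{-d/2}$ and $(t-\tau)^{-d/2}$. The known remedy is the
cancellation identity of \cite{JSS}, which is used for short time gaps in
\cite{RSS,KM}, together with the free decay for long gaps. We follow this
division, with two changes. First, we divide the fundamental solution by the
free one and pass to pseudoconformal variables, so that both singularities
become one. Second, we split the potential by frequency and use the
cancellation only against higher frequencies of the solution, and only for
the parabolic time of each piece. The whole Dyson series is then summed by one
product estimate, Lemma \ref{le:product}.

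We do not treat $d\le2$, nor potentials that have bound states. The optimal
time regularity for $d\ge4$ is also left open.

\bigskip

\noindent{\bf Notations:} $\|\cdot\|_p$ is the norm of $L^p(\R^d)$ and
$\|\cdot\|_{p\to r}$ is the operator norm from $L^p$ to $L^r$;

$\la x\ra=(1+|x|^2)^{1/2}$, $\la f,g\ra=\int\overline fg\,dx$ and
$\hat f(\xi)=\int e^{-ix\cdot\xi}f\,dx$;

$K(t,x)=(4\pi it)^{-d/2}e^{i|x|^2/4t}$ is the kernel of $e^{it\Delta}$;

$\zeta$ is a smooth radial function, equal to $1$ on the unit ball and
supported in the ball of radius $2$. For $N\in2^{\mathbb Z}$ we set
$P_{\le N}=\zeta(D/N)$ and $P_N=P_{\le N}-P_{\le N/2}$. Sums over $N$ and $M$
are dyadic;

$B$ is a ball in $\R^d$, and $\chi$ is multiplication by its indicator
function.

\section{Preliminaries. The classes of potentials.}\label{se:prelim}

All potentials are real and measurable in $(t,x)$. For $\alpha=m+\kappa$, with
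$m\ge0$ an integer and $0\le\kappa<1$, and for $\rho\ge0$, put
$$
\|V\|_{\alpha,\rho}=\sum_{|\nu|\le m}\sup_{t,x}\la x\ra^\rho
|\partial_x^\nu V(t,x)|
+\sum_{|\nu|=m}\ \sup_{t,\ 0<|x-x'|\le1}\la x\ra^\rho
\frac{|\partial_x^\nu V(t,x)-\partial_x^\nu V(t,x')|}{|x-x'|^\kappa}.
$$
For $1\le p\le d/2$ let $X_p$ consist of the potentials with
$V(t)\in L^{d/2}$ for every $t$ and
$$
\|V\|_{X_p}=\sum_NN^{\frac dp-2}\sup_t\|P_NV(t)\|_p<\infty .
$$
This is the Chemin--Lerner version of $L^\infty_t\dot B^{d/p-2}_{p,1}$. The
norm is invariant under the scaling $V\mapsto N^2V(N^2t,Nx)$, and under
translation along any measurable path. Bernstein's inequality
\begin{equation}\label{bern}
\|F\|_r\le CR^{\frac dp-\frac dr}\|F\|_p,\qquad p\le r,\quad
{\rm supp}\,\hat F\subset\{|\xi|\le R\},
\end{equation}
shows that $X_p\subset X_r\subset L^\infty_tL^{d/2}_x$ for $p\le r\le d/2$.
The critical exponent will be
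$$p_*=\frac{2d}{d+2}\in\Big(1,\frac d2\Big).$$
We use the following hypotheses.

\bigskip

\noindent{\bf (H1)} $V\in X_p$ for some $1\le p<p_*$.

\medskip

\noindent{\bf (H2)} $V$ satisfies (H1), and is a limit in $X_p$ of bounded
potentials, each supported in some cylinder $\R\times B$.

\medskip

\noindent{\bf (H3)} $d=3$, $V$ is bounded and supported in a cylinder
$\R\times B$, and for some $A>0$, $\beta>1/4$,
$$|V(t,x)-V(t',x)|\le A|t-t'|^\beta\qquad\text{for all }t,\ t',\ x.$$

\bigskip

\noindent By the embeddings above we may, and always do, take $p>1$ in (H1)
and (H2). The next proposition gives a concrete sufficient condition. It is
proved in the Appendix.

\begin{proposition}\label{pr:holder}
Suppose that

\medskip

\noindent{\bf (H2')} $\|V\|_{\alpha,\rho}<\infty$ for some
$\alpha>\frac{d-2}2$ and $\rho>\frac{d+2}2$.

\medskip

\noindent Then (H2) holds with $p=p(d,\alpha,\rho)$, and
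$\|V\|_{X_p}\le C\|V\|_{\alpha,\rho}$.
\end{proposition}

We recall how the propagator is defined. The endpoint Strichartz estimate of
Keel and Tao \cite{KT} states that, on any time interval containing $s$,
$$
\|u\|_{L^\infty_tL^2_x\cap L^2_tL_x^{2d/(d-2)}}\le C_d\left(\|u(s)\|_2+
\|(i\partial_t+\Delta)u\|_{L^1_tL^2_x+L^2_tL_x^{2d/(d+2)}}\right).
$$
Hence there is $c_d>0$ with the following property, see also \cite{RS,Ya}.
Let $V=V'+V''$, with $\sup_t\|V'(t)\|_{d/2}\le c_d$ and $V''$ bounded. Then a
contraction argument on short intervals solves \eqref{eq}--\eqref{ic} uniquely
in $C_tL^2_x\cap L^2_{t,loc}L_x^{2d/(d-2)}$. The propagator $U(t,s)$ is
unitary and obeys Duhamel's formula. In operator norm it depends continuously
on perturbations of $V$ in $L^\infty_tL^{d/2}_x$. If $V''=0$ the contraction
works on the whole line, and
\begin{equation}\label{strich}
\|U(\cdot,0)f\|_{L^2(\R,L^{2d/(d-2)})}\le C\|f\|_2 .
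\end{equation}
Every $V\in X_p$ has such a decomposition: take $V''=P_{\le N}V$ with $N$
large. Since $U(s,t)=U(t,s)^*$, it is enough to prove \eqref{disp} for $t>s$.

\section{Main Results}\label{se:main}

\begin{theorem}\label{th:small}
Assume (H1). There are $\ve_0,\ C_0>0$, depending only on $d$ and $p$, such
that:
\begin{enumerate}
\item[(i)] if $\|V\|_{X_p}\le\ve_0$, then for all $t\ne s$
$$\|U(t,s)-e^{i(t-s)\Delta}\|_{1\to\infty}\le
C_0\|V\|_{X_p}|t-s|^{-d/2};$$
\item[(ii)] for $V$ of any size there is $\Lambda=\Lambda(V)$ such that
$$\|U(t,s)\|_{1\to\infty}\le C_0e^{\Lambda|t-s|}|t-s|^{-d/2}.$$
\end{enumerate}
\end{theorem}

\begin{theorem}\label{th:large}
Assume one of (H2), (H2') or (H3), with no restriction on the size of $V$.
Then \eqref{disp} holds if and only if
\begin{equation}\label{sojourn}
\int_\R\|U(t,0)f\|^2_{L^2(B)}\,dt<\infty\qquad
\text{for every $f\in L^2$ and every ball $B$.}
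\end{equation}
In particular \eqref{disp} holds if $\sup_t\|V(t)\|_{d/2}\le c_d$.
\end{theorem}

For the counterexamples fix a real $\varphi\in C_c^\infty(\{|x|<1\})$,
$\varphi\not\equiv0$. Fix also a real $\theta\in C^\infty(\R)$ with $\theta=1$
on $(-\infty,1/2]$ and $\theta=0$ on $[1,\infty)$. For $t>0$ put
$$
V^\flat(t,x)=\theta(t)\,t^{\frac{d-2}2}\varphi(x)\cos\frac{|x|^2}{4t},\qquad
V^\sharp(t,x)=\theta\Big(\frac1t\Big)\,t^{-\frac{d+2}2}
\varphi\Big(\frac xt\Big)\cos\frac{|x|^2}{4t},
$$
and let both vanish for $t\le0$.

\begin{theorem}\label{th:counter}
Let $\ve\ne0$ be real.
\begin{enumerate}
\item[(i)] $\|V^\flat\|_{(d-2)/2,\rho}<\infty$ for every $\rho$. If $d=3$,
then also $|V^\flat(t,x)-V^\flat(t',x)|\le C|t-t'|^{1/4}$. For
$V=\ve V^\flat$ and every $t>0$ there is $g\in C_c^\infty$ with
$U(0,t)g\notin L^\infty$.
\item[(ii)] $\|V^\sharp\|_{\alpha,(d+2)/2}<\infty$ for every $\alpha$, and
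$V^\sharp\in X_{p_*}$. For $V=\ve V^\sharp$ there is $f\in C_c^\infty$ with
$$\liminf_{t\to\infty}\frac{t^{d/2}}{\log t}\|U(t,0)f\|_\infty>0 .$$
\end{enumerate}
\end{theorem}

Call a normed class of potentials \emph{dispersive} if \eqref{disp} holds for
all of its elements of sufficiently small norm.

\begin{corollary}\label{co:main}
Let $d\ge3$, $\alpha,\rho\ge0$, $1\le p\le d/2$ and $0\le\beta\le1$.
\begin{enumerate}
\item[(i)] The class $\{\|V\|_{\alpha,\rho}<\infty\}$ is dispersive if and
only if $\alpha>\frac{d-2}2$ and $\rho>\frac{d+2}2$.
\item[(ii)] $X_p$ is dispersive if and only if $p<\frac{2d}{d+2}$.
\item[(iii)] For $d=3$, the class of potentials in
$L^\infty_tC^\alpha_x\cap C^\beta_tL^\infty_x$ supported in $|x|\le1$ is
dispersive if and only if $\alpha>\frac12$ or $\beta>\frac14$.
\end{enumerate}
\end{corollary}

\begin{remark}
For $d=3$ the potential $\ve V^\flat$ is H\"older continuous, compactly
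supported in space-time, and as small as we like. So ${\cal F}_tV$ in
\eqref{rs} cannot be replaced by a bound on $\sup_t|V(t,x)|$. Our classes do
not contain the one of \cite{RS}, which allows potentials that are both rough
and unbounded in $x$. Conversely, \cite{RS} covers neither $d\ge4$, nor
general time dependence, nor large potentials.
\end{remark}

\begin{remark}
For small $\|V\|_{X_p}$, Theorem \ref{th:small}(i) bounds the modulus of the
kernel of $U(t,s)$ from below as well as from above by multiples of
$|t-s|^{-d/2}$. It also allows singular scatterers in arbitrary motion. Indeed
$W=e^{-|x|}|x|^{-a}$, $0<a<2$, satisfies $\|P_NW\|_1\le C\min(1,N^{a-d})$.
Hence $\|W*\mu_t\|_{X_1}\le C\sup_t|\mu_t|(\R^d)$ for any measurable family of
real measures $\mu_t$.
\end{remark}

\begin{remark}
For small $\ve$, both potentials of Theorem \ref{th:counter} satisfy
\eqref{strich}, hence \eqref{sojourn}. So the equivalence in Theorem
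\ref{th:large} also fails at the endpoints.
\end{remark}

The positive results are deduced from the estimates of Section \ref{se:prop}.

\medskip

\noindent\textbf{Proof of Theorem \ref{th:small}} Apply Theorem
\ref{th:dyson} with $V_1=V$, $V_2=0$ for (i), and with $V_1=0$, $V_2=V$,
$I=\R$ for (ii). $\Box$

\medskip

\noindent\textbf{Proof of Theorem \ref{th:large}} Suppose \eqref{disp} holds.
Together with unitarity it gives, for every ball,
\begin{equation}\label{locdec}
\|\chi U(t,s)\chi\|_{2\to2}\le C\la t-s\ra^{-d/2},\qquad t,s\in\R .
\end{equation}
The right hand side is integrable, so \eqref{sojourn} follows by a $TT^*$
argument. The last sentence of the theorem follows from the equivalence and
\eqref{strich}.

Now assume \eqref{sojourn}. Under (H3), Theorem \ref{th:local} with $V_1=0$
gives \eqref{locdec}, and then Theorem \ref{th:time} gives \eqref{disp}. By
Proposition \ref{pr:holder} it remains to consider (H2).

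Write $V=V_1+V_2$, where $\|V_1\|_{X_p}\le\ve_0$ and $V_2\in X_p$ is bounded
and supported in $\R\times B$. Theorem \ref{th:local} gives \eqref{locdec}. By
Theorem \ref{th:small}(ii) we may fix $s,t$ with $t-s>2$. Let
$$I=[s,s+1]\cup[t-1,t],\qquad J=(s+1,t-1),$$
and let $\tilde U$ be the propagator of $V_1+\one_IV_2$. Since $|I|=2$,
Theorem \ref{th:dyson} shows that $\tilde U$ satisfies \eqref{disp}, with a
constant independent of the choice of $I$. In particular, for $r\in J$,
$$
\|\chi\tilde U(r,s)\|_{1\to2}\le C\la r-s\ra^{-d/2},\qquad
\|\tilde U(t,r)\chi\|_{2\to\infty}\le C\la t-r\ra^{-d/2}.
$$
Two applications of Duhamel's formula give
\begin{align*}
U(t,s)={}&\tilde U(t,s)-i\int_J\tilde U(t,r)V_2(r)\tilde U(r,s)\,dr\\
&-\iint_{r,r'\in J,\ r<r'}\tilde U(t,r')V_2(r')U(r',r)V_2(r)\tilde U(r,s)
\,dr\,dr' .
\end{align*}
We have $V_2=\chi V_2\chi$, and
$\la\cdot\ra^{-d/2}*\la\cdot\ra^{-d/2}\le C\la\cdot\ra^{-d/2}$ on $\R$. So by
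\eqref{locdec} each term maps $L^1$ to $L^\infty$ with norm at most
$C(t-s)^{-d/2}$. $\Box$

\medskip

\noindent\textbf{Proof of Theorem \ref{th:counter}} For $\Re z>0$ let
$h_z(x)=(4\pi z)^{-d/2}e^{-|x|^2/4z}$. Then $e^{i\tau\Delta}h_z=h_{z+i\tau}$.
For $\delta>0$ we have $\|h_\delta\|_1=1$ and
$\|h_{\delta+i\tau}\|_2=C\delta^{-d/4}$. We will also use that
$\int e^{i\lambda|x|^2}F\,dx\to0$ as $|\lambda|\to\infty$ when $F\in L^1$.
This is the Riemann--Lebesgue lemma in the variable $|x|^2$.

$(i)$ For $0<t\le1$ the $C^k$ norm of $\varphi(x)\cos(|x|^2/4t)$ is at most
$C_kt^{-k}$. By interpolation this also holds for non-integer $k$, which gives
the first claim. For $d=3$ we have $|V^\flat|\le Ct^{1/2}$ and
$|\partial_tV^\flat|\le Ct^{-3/2}$. To compare the times $t\ge0$ and
$t+\eta$, $0<\eta\le1$, use the second bound if $\eta\le t^2$ and the first
one otherwise. Either way the difference is at most $C\eta^{1/4}$.

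Fix $t>0$. Since $U(t,0)\varphi\ne0$, we can choose $g\in C_c^\infty$ such
that $v(\tau)=U(\tau,t)g$ satisfies
$\int\varphi\,v(0)\,dx=\la U(t,0)\varphi,g\ra\ne0$. By Duhamel's formula
$$
\la h_\delta,v(0)\ra=\la h_\delta,e^{-it\Delta}g\ra
+i\int_0^t\la h_{\delta+i\tau},V(\tau)v(\tau)\ra\,d\tau .
$$
Let $\delta\to0$. The first term stays bounded. The times $\tau\le\sqrt\delta$
contribute at most $C\delta^{-d/4}\int_0^{\sqrt\delta}\tau^{d/2-1}d\tau\le C$.
For $\sqrt\delta\le\tau\le1$ and $|x|\le1$ we have
$$h_{\delta+i\tau}(x)=K(\tau,x)\big(1+O(\delta/\tau^2)\big),$$
and the error contributes at most
$C\int_{\sqrt\delta}^\infty\delta\tau^{-3}d\tau\le C$. Therefore
$$
\la h_\delta,v(0)\ra=i\int_{\sqrt\delta}^t\la K(\tau),V(\tau)v(\tau)\ra\,d\tau
+O(1).
$$
Since $v$ is continuous in $L^2$, there is a constant $c\ne0$ such that, as
$\tau\to0$,
$$
\tau\la K(\tau),V(\tau)v(\tau)\ra=c\,\ve\,\theta(\tau)\int\varphi(x)
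\big(1+e^{-i|x|^2/2\tau}\big)v(\tau,x)\,dx\longrightarrow
c\,\ve\int\varphi\,v(0)\,dx\ne0 .
$$
Thus $|\la h_\delta,v(0)\ra|$ grows like $\log(1/\delta)$, and
$v(0)\notin L^\infty$.

$(ii)$ The potential $V^\sharp$ is supported in $t\ge1$, $|x|\le t$, and
$|\partial_x^\nu V^\sharp|\le C_\nu t^{-(d+2)/2}$. This proves the first
claim. It also shows that $\|\partial_x^\nu V^\sharp(t)\|_{p_*}\le C_\nu$,
because $d/p_*=(d+2)/2$. Hence $\|P_NV^\sharp(t)\|_{p_*}\le C_k\la N\ra^{-k}$
for all $k$. As $d/p_*-2>0$, we get $V^\sharp\in X_{p_*}$.

Let $u(\tau)=U(\tau,0)f$ with $f\in C_c^\infty$. Then
$$
\la h_t,u(t)\ra=\la h_{t-it},f\ra
-i\int_1^t\la h_{t-it+i\tau},V(\tau)u(\tau)\ra\,d\tau .
$$
The first term is $O(t^{-d/2})$. The times $\tau\ge\sqrt t$ contribute at most
$$Ct^{-d/4}\int_{\sqrt t}^\infty\tau^{-(d+2)/2}d\tau\le Ct^{-d/2}.$$
For $1\le\tau\le\sqrt t$ and $|x|\le\tau$ we have
$$h_{t-it+i\tau}(x)=(4\pi(1-i)t)^{-d/2}\big(1+O(\tau^2/t)\big).$$
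Moreover $\|V(\tau)u(\tau)\|_1\le\|V(\tau)\|_2\|f\|_2\le C/\tau$. So the error
again contributes $O(t^{-d/2})$, and for some $c>0$
\begin{equation}\label{low}
t^{d/2}\|u(t)\|_\infty\ge c\left|\int_1^{\sqrt t}\int V(\tau,x)u(\tau,x)
\,dx\,d\tau\right|-C .
\end{equation}
Because $V\in L^1_tL^\infty_x$, the operators $e^{-i\tau\Delta}U(\tau,0)$
converge in norm, as $\tau\to\infty$, to a unitary operator $\Omega$. The
formula for $K$ gives $u(\tau,x)=K(\tau,x)\Phi_\tau(x/\tau)$, where
$$
\Phi_\tau(X)=\big(e^{i|\cdot|^2/4\tau}e^{-i\tau\Delta}u(\tau)\big)^{\wedge}
(X/2)\longrightarrow\Phi_\infty(X)=\widehat{\Omega f}(X/2)\quad
\text{in }L^2 .
$$
Since $\Omega$ is unitary, we can choose $f\in C_c^\infty$ with
$\int\varphi\,\Phi_\infty\,dX\ne0$. For $\tau\ge2$,
$$
\tau\int Vu\,dx=\frac\ve2(4\pi i)^{-d/2}\int\varphi(X)
\big(1+e^{i\tau|X|^2/2}\big)\Phi_\tau(X)\,dX ,
$$
which has a nonzero limit as $\tau\to\infty$. Now \eqref{low} gives the
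result. $\Box$

\medskip

\noindent\textbf{Proof of Corollary \ref{co:main}} The sufficiency follows
from Theorem \ref{th:small} and Proposition \ref{pr:holder}, except for the
case $\beta>1/4$ of (iii), which follows from Theorem \ref{th:large}. For the
necessity use $\ve V^\flat$ or $\ve V^\sharp$ in (i), $\ve V^\sharp$ in (ii),
and $\ve V^\flat$ in (iii). $\Box$

\section{Propagator Estimates}\label{se:prop}

We first sum the Dyson series under (H1). Next we derive local decay from
\eqref{sojourn}. Finally we treat potentials that are H\"older continuous in
time.

Fix $1<p<p_*$ and put
$$
\frac1q=1-\frac1p,\qquad \gamma=d\Big(\frac1p-\frac12\Big).
$$
The condition $p<p_*$ says exactly that $\gamma>1$. Let ${\cal W}$ be the
algebra of functions $w=c+v$ with $c\in\C$ and $\hat v\in L^1$. The group
$e^{i\sigma\Delta}$ acts on ${\cal W}$ as a Fourier multiplier and fixes the
constants. We define the norms, possibly infinite,
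$$
\|w\|_Y=|c|+\sum_MM^{d/q}\|P_Mv\|_q,\qquad
\|w\|_Z=\sup_{\sigma\ge0}\|e^{i\sigma\Delta}w\|_Y .
$$
Then $\|1\|_Z=1$, and \eqref{bern} gives
$\|w\|_\infty\le C\|w\|_Y\le C\|w\|_Z$. The following lemma is proved in the
Appendix.

\begin{lemma}\label{le:product}
Let $F\in L^p$ with $\hat F$ supported in $|\xi|\le R$, and let
$w\in{\cal W}$. Then for all $\sigma\ge0$
$$
\|e^{i\sigma\Delta}(Fw)\|_Z\le
C\frac{R^{d/p}\|F\|_p}{(1+R^2\sigma)^{\gamma}}\|w\|_Z ,
$$
where $C$ depends only on $d$ and $p$.
\end{lemma}

\begin{theorem}\label{th:dyson}
There are $\ve_0,\ C_0>0$, depending only on $d$ and $p$, with the following
property. Let $V_1,V_2\in X_p$ and $\|V_1\|_{X_p}\le\ve_0$. There is
$\Lambda=\Lambda(V_2)$ such that, for every measurable $I\subset\R$, the
propagator of $V=V_1+\one_I(t)V_2$ satisfies
$$
\|U(t,s)\|_{1\to\infty}\le C_0e^{\Lambda|I\cap[s,t]|}(t-s)^{-d/2},
\qquad s<t .
$$
If $V_2=0$, then
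$\|U(t,s)-e^{i(t-s)\Delta}\|_{1\to\infty}\le C_0\|V_1\|_{X_p}(t-s)^{-d/2}$.
\end{theorem}

\noindent\textbf{Proof of Theorem \ref{th:dyson}} We may take $s=0$. The
potentials $V^m=\sum_{2^{-m}\le N\le2^m}P_NV$ converge to $V$ in
$L^\infty_tL_x^{d/2}$, so their propagators converge in the $L^2$ operator
norm. Bounds from $L^1$ to $L^\infty$ pass to such limits. It therefore
suffices to treat $V^m$, with constants independent of $m$.

By the H\"older and Hausdorff--Young inequalities, $\|\widehat{V^m}(\tau)\|_1$
is bounded in $\tau$. In particular $V^m$ is bounded, and its propagator is
the sum, in the $L^2$ operator norm, of the Dyson terms
$$
U_0(t)=e^{it\Delta},\qquad
U_n(t)=-i\int_0^te^{i(t-\tau)\Delta}V^m(\tau)U_{n-1}(\tau)\,d\tau .
$$
For $y\in\R^d$ define functions $\psi_n(t)=\psi_{n,y}(t)\in{\cal W}$ by
$\psi_0=1$ and
\begin{equation}\label{psin}
\psi_n(t)=-i\int_0^te^{i(\frac1\tau-\frac1t)\Delta}
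\big[V^m(\tau,y+\tau\,\cdot)\,\psi_{n-1}(\tau)\big]d\tau .
\end{equation}
Expanding $V^m$ in plane waves writes $\psi_{n,y}(t,X)$ as an absolutely
convergent integral. It is thus bounded for bounded $t$, and continuous in
$(t,X,y)$.

We claim that $U_n(t)$ has the kernel
\begin{equation}\label{kernel}
K(t,x-y)\,\psi_{n,y}\Big(t,\frac{x-y}t\Big).
\end{equation}
For $\psi\in{\cal W}$ and $0<\tau<t$ we have the pseudoconformal identity
$$
e^{i(t-\tau)\Delta}\Big[K(\tau,\cdot-y)\psi\Big(\frac{\cdot-y}\tau\Big)\Big]
=K(t,\cdot-y)\big(e^{i(\frac1\tau-\frac1t)\Delta}\psi\big)
\Big(\frac{\cdot-y}t\Big)
$$
in the sense of tempered distributions. For $\psi(X)=e^{ik\cdot X}$ it follows
from $K(\tau,z)e^{ik\cdot z/\tau}=e^{-i|k|^2/\tau}K(\tau,z+2k)$, and the
general case follows by superposition. Now \eqref{kernel} is proved by
induction. Test the integrand in the definition of $U_n(t)$ against Schwartz
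functions, apply the identity for each $\tau>0$, and integrate in $\tau$.

It remains to bound $\psi_n$ in $Z$, uniformly in $y$. Put
$$
a_N=N^{\frac dp-2}\sup_\tau\|P_NV_1(\tau)\|_p,\qquad
b_N=N^{\frac dp-2}\sup_\tau\|P_NV_2(\tau)\|_p .
$$
We apply Lemma \ref{le:product} to $F=(P_NV)(\tau,y+\tau\,\cdot)$, with
$R=2N\tau$ and $\sigma=\frac1\tau-\frac1t$. Then
$$
R^{d/p}\|F\|_p\le2^{d/p}N^2\big(a_N+\one_I(\tau)b_N\big),\qquad
R^2\sigma=4N^2\frac{\tau(t-\tau)}t\ge N^2\min(\tau,t-\tau).
$$
By \eqref{psin} and Minkowski's inequality,
\begin{equation}\label{volterra}
\|\psi_n(t)\|_Z\le C_1\sum_N\int_0^t
\frac{N^2\big(a_N+\one_I(\tau)b_N\big)}{(1+N^2\min(\tau,t-\tau))^\gamma}
\|\psi_{n-1}(\tau)\|_Z\,d\tau .
\end{equation}
Since $\gamma>1$, for every $N$ and $t$ we have
$$
C_1\int_0^t\frac{N^2\,d\tau}{(1+N^2\min(\tau,t-\tau))^\gamma}\le
\frac{2C_1}{\gamma-1}=:C_2 .
$$
Choose $\ve_0\le1/(4C_2)$, and so small that $\|V_1\|_{X_p}\le\ve_0$ implies
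$\sup_t\|V_1(t)\|_{d/2}\le c_d$. If $V_2=0$, then \eqref{volterra} gives
$\|\psi_n(t)\|_Z\le(C_2\|V_1\|_{X_p})^n$. Summing \eqref{kernel} over $n\ge1$
proves the last claim.

If $V_2\ne0$, choose $N_0$ with $\sum_{N>N_0}b_N\le\ve_0$, and put
$$
\Lambda=4C_1N_0^2\|V_2\|_{X_p},\qquad E(t)=e^{\Lambda|I\cap[0,t]|}.
$$
The function $E$ is nondecreasing, and
$\int_0^t\one_IE\,d\tau\le E(t)/\Lambda$. Replace $\|\psi_{n-1}(\tau)\|_Z$ by
$E(\tau)$ in \eqref{volterra}. The terms $a_N$, the terms $b_N$ with $N>N_0$,
and the terms $b_N$ with $N\le N_0$ then give three sums, each at most
$E(t)/4$. By induction $\|\psi_n(t)\|_Z\le(3/4)^nE(t)$. Summing \eqref{kernel}
over $n\ge0$ completes the proof. $\Box$

\medskip

The next proof adapts the localization argument used for Wiener type lemmas
on matrices with off-diagonal decay \cite{Ja,Sj}.

\begin{theorem}\label{th:local}
Let $V=V_1+V_2$, where $\|V_1\|_{X_p}\le\ve_0$ and $V_2$ is bounded and
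supported in $\R\times B$. Then \eqref{sojourn} implies \eqref{locdec} for
this ball $B$.
\end{theorem}

\noindent\textbf{Proof of Theorem \ref{th:local}} All functions of time in
this proof take values in $L^2(B)$, unless stated otherwise. Let $U^{(1)}$ be
the propagator of $V_1$, and put
$$
GF(t)=\int_{-\infty}^t\chi U^{(1)}(t,r)V_2(r)F(r)\,dr .
$$
By Theorem \ref{th:dyson} and unitarity, the kernel of $G$ has operator norm
at most $C\la t-r\ra^{-d/2}$.

We first invert $1+iG$ on a bounded interval $J$. By \eqref{sojourn} and the
closed graph theorem, $S:f\mapsto\chi U(\cdot,0)f$ is bounded from $L^2$ to
$L^2(\R,L^2(B))$. On $L^2(J,L^2(B))$ consider
$$
T_JF(t)=\int_{J\cap(-\infty,t)}\chi U(t,r)F(r)\,dr .
$$
Unitarity gives $\|T_J\|\le|J|$. If $J'$ and $J''$ are the left and right
halves of $J$, then
$$T_J=(T_{J'}\oplus T_{J''})+\one_{J''}SS^*\one_{J'}.$$
Repeated bisection therefore gives $\|T_J\|\le C\log(2+|J|)$.

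Let $F$ be supported in $J$, and put $H=(1+iG)F$. The $L^2(\R^d)$ valued
function $z(t)=-i\int_{-\infty}^tU^{(1)}(t,r)V_2F\,dr$ satisfies $F=H+\chi z$.
Hence it solves
$$
i\partial_tz=(-\Delta+V_1)z+V_2F=(-\Delta+V)z+V_2H,\qquad z(\inf J)=0 .
$$
It follows that $F=H-iT_JV_2H$ on $J$, and so
\begin{equation}\label{invert}
\|F\|_{L^2(J)}\le C\log(2+|J|)\,\|(1+iG)F\|_{L^2(J)} .
\end{equation}

Now fix $s\in\R$ and $f\in L^2(B)$ with $\|f\|_2=1$. Put
$$u(t)=\one_{t\ge s}\,\chi U(t,s)f,\qquad
u^{(1)}(t)=\one_{t\ge s}\,\chi U^{(1)}(t,s)f.$$
Then $(1+iG)u=u^{(1)}$ and $\|u^{(1)}(t)\|_2\le C\la t-s\ra^{-d/2}$. For
$L\ge2$ and $j\in\mathbb Z$ let
$$
t_j=s+jL,\quad I_j=[t_j,t_{j+1}],\quad J_j=[t_{j-1},t_{j+2}],\quad
c_j=\|u\|_{L^2(I_j)}\le\sqrt L .
$$
Let $\eta_j$ be the continuous piecewise linear function that equals $1$ on
$I_j$ and vanishes outside $J_j$. We have
$$(1+iG)(\eta_ju)=\eta_ju^{(1)}+i[G,\eta_j]u .$$
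The kernel of the commutator has norm at most
$C\la t-r\ra^{-d/2}\min(1,|t-r|/L)$. By Young's inequality and $d\ge3$, the
norm of the commutator from $L^2(I_k)$ to $L^2(J_j)$ is at most
$$
C\int_{(j-k-2)L}^{(j-k+2)L}\la\tau\ra^{-d/2}\min\Big(1,\frac{|\tau|}L\Big)d\tau
\le CL^{-1/2}e_{j-k},\qquad e_j:=\la j\ra^{-d/2}.
$$
So \eqref{invert}, applied to $\eta_ju$ on $J_j$, gives
$$
c_j\le C_Le_j+CL^{-1/2}\log L\,(e*c)_j ,
$$
with constants independent of $s$ and $f$. The sequence $c$ is bounded,
$e\in\ell^1$ and $e*e\le Ce$. Fixing $L$ large and iterating, we obtain
$c_j\le Ce_j$. Inserting this into $u=u^{(1)}-iGu$ yields
$\|u(t)\|_2\le C\la t-s\ra^{-d/2}$. This is \eqref{locdec} for $t\ge s$. The
case $t<s$ follows by taking adjoints. $\Box$

\medskip

For the rest of this section assume (H3). Since $V$ is bounded we may decrease
$\beta$, so that $1/4<\beta<1/2$. We need two oscillatory estimates, both
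proved in the Appendix.

\begin{lemma}\label{le:osc}
Let $f,g\in L^1\cap L^2$.
\begin{enumerate}
\item[(a)] Let $0<T\le1$, and let $h:[0,T]\to L^2(B)$ satisfy
$\|h(\tau)\|_2\le1$ and
$\|h(\tau)-h(\tau')\|_2\le(|\tau-\tau'|/T^2)^\beta$. Then
$$\left|\int_0^T\la h(\tau),e^{\pm i\tau\Delta}f\ra\,d\tau\right|
\le CT^{-1/2}\|f\|_1 .$$
\item[(b)] For $t>0$,
$$\left|\int_0^{\min(1,t/2)}\la e^{i(\tau-t)\Delta}g,V(\tau)e^{i\tau\Delta}f\ra
\,d\tau\right|\le Ct^{-3/2}\|f\|_1\|g\|_1 .$$
\end{enumerate}
The constants depend only on $B$, $A$, $\beta$ and $\sup|V|$.
\end{lemma}

\begin{theorem}\label{th:time}
If (H3) and \eqref{locdec} hold for the same ball $B$, then \eqref{disp}
holds.
\end{theorem}

\noindent\textbf{Proof of Theorem \ref{th:time}} The hypotheses are invariant
under time translation, and under time reversal combined with complex
conjugation. So we take $s=0<t$. Let $f,g\in L^1\cap L^2$ with
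$\|f\|_1=\|g\|_1=1$, and put
$$
u(r)=U(r,0)f,\quad u_0(r)=e^{ir\Delta}f,\quad
v(r)=U(r,t)g,\quad v_0(r)=e^{i(r-t)\Delta}g .
$$

We start from the bound
\begin{equation}\label{deriv}
\|\partial_r^j\,\chi e^{ir\Delta}\chi\|_{2\to2}\le
C\min(1,|r|)^{-2j}\la r\ra^{-3/2},\qquad r\ne0,\quad j=0,1,2 .
\end{equation}
To see it, note that $\partial_r^jK(r,x-z)$ is $K(r,x-z)$ times a polynomial
in $x$ and $z$. Its coefficients are $O(\min(1,|r|)^{-2j})$. Each monomial
gives the operator $\chi e^{ir\Delta}\chi$ between two bounded
multiplications, and $\|\chi e^{ir\Delta}\chi\|_{2\to2}\le C\la r\ra^{-3/2}$.

For $0<T\le1$ and $r\ge2T$ define
$$
w_T(r)=\chi\int_0^Te^{i(r-\tau)\Delta}V(\tau)u_0(\tau)\,d\tau .
$$
Let $\phi\in L^2(B)$ have norm one, and let $j=0,1$. By \eqref{deriv} and
(H3), the function
$h(\tau)=V(\tau)\,\partial_r^j\chi e^{i(\tau-r)\Delta}\phi$ satisfies the
hypotheses of Lemma \ref{le:osc}(a), up to a factor
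$CT^{-2j}\la r\ra^{-3/2}$. By duality
\begin{equation}\label{wT}
\|\partial_r^jw_T(r)\|_2\le CT^{-\frac12-2j}\la r\ra^{-3/2},\qquad
r\ge2T,\quad j=0,1 .
\end{equation}

Let $u_1(r)=-i\int_0^re^{i(r-\tau)\Delta}Vu_0\,d\tau$. On $[0,T]$, with
$T=\min(1,r/2)$, we use \eqref{wT}. On $[T,r]$ we use \eqref{deriv} with
$j=0$, and $\|Vu_0(\tau)\|_2\le C\tau^{-3/2}$. This gives
$$\|\chi u_1(r)\|_2\le C\omega(r),\qquad\omega(r):=r^{-1/2}\la r\ra^{-1}.$$
Since $u(r)-u_0(r)=u_1(r)-i\int_0^rU(r,\tau)Vu_1\,d\tau$, the hypothesis
\eqref{locdec} yields
\begin{equation}\label{remainder}
\|\chi(u-u_0)(r)\|_2\le C\omega(r),\qquad r>0 .
\end{equation}
By time reversal, $\|\chi(v-v_0)(r)\|_2\le C\omega(t-r)$ for $r<t$.

Apply Duhamel's formula to both factors of
$\la g,U(t,0)f\ra=\la v(t/2),u(t/2)\ra$:
\begin{align*}
\la g,U(t,0)f\ra={}&\la g,e^{it\Delta}f\ra
-i\int_0^{t/2}\la v_0,Vu\ra\,dr-i\int_{t/2}^t\la Vv,u_0\ra\,dr'\\
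&-\int_{t/2}^t\int_0^{t/2}\la V(r')v(r'),e^{i(r'-r)\Delta}V(r)u(r)\ra\,dr\,dr'.
\end{align*}
We show that every term is $O(t^{-3/2})$. This is clear for the first one. In
the second, $\|v_0(r)\|_\infty\le Ct^{-3/2}$. The contribution of $u-u_0$ is
then controlled by \eqref{remainder}, because $\omega$ is integrable. The
contribution of $u_0$ is controlled by Lemma \ref{le:osc}(b) for $r\le1$, and
by $\|u_0(r)\|_\infty\le Cr^{-3/2}$ for $r\ge1$. The third term is the time
reversal of the second.

For the double integral let $T=\min(1,t/4)$, and write
$$
Vu=F_0+F_1,\quad F_0=\one_{[0,T]}Vu_0,\qquad
Vv=G_0+G_1,\quad G_0=\one_{[t-T,t]}Vv_0 .
$$
By \eqref{remainder} we have $\|F_1(r)\|_2\le Cm(r)$ and
$\|G_1(r')\|_2\le Cm(t-r')$, where
$$
m(r)=\omega(r)+\one_{r>T}\,r^{-3/2},\qquad\int_0^\infty m\,dr\le CT^{-1/2},
\qquad m(r)\le Cr^{-3/2}\ \text{ for }r\ge1 .
$$
Each of the four resulting terms is at most $CT^{-1}\la t\ra^{-3/2}$:
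\begin{itemize}
\item The pair $G_1,F_1$ gives at most
$C\iint m(t-r')\la r'-r\ra^{-3/2}m(r)\,dr\,dr'$. For $t\le4$ use the bound on
$\int m$ twice. For $t>4$ use that one of $r$, $r'-r$, $t-r'$ is at least
$t/3$.
\item The pair $G_1,F_0$ gives $\int_{t/2}^t\la G_1(r'),w_T(r')\ra\,dr'$. Use
\eqref{wT} with $j=0$, which applies because $r'\ge t/2\ge2T$. The pair
$G_0,F_1$ is its time reversal.
\item The pair $G_0,F_0$ gives
$\int_0^T\la e^{-i\tau\Delta}g,V(t-\tau)w_T(t-\tau)\ra\,d\tau$. By \eqref{wT}
and (H3), the function $V(t-\tau)w_T(t-\tau)$ satisfies the hypotheses of
Lemma \ref{le:osc}(a), up to a factor $CT^{-1/2}\la t\ra^{-3/2}$.
\end{itemize}
Finally $T^{-1}\la t\ra^{-3/2}\le Ct^{-3/2}$, and the theorem is proved.
$\Box$

\section{Appendix}

\subsection{The product estimate}

\noindent\textbf{Proof of Lemma \ref{le:product}} The right hand side
decreases in $\sigma$. It is therefore enough to prove the estimate with the
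norm of $Y$ on the left. We use the free estimate
$\|e^{i\sigma\Delta}\|_{p\to q}\le C\sigma^{-\gamma}$ and the relation
$2\gamma=d/p-d/q$. Summing a geometric series also gives
\begin{equation}\label{band}
\|G\|_Y\le CR'^{\,d/q}\|G\|_q\qquad\text{if }G\in{\cal W}\cap L^q,\quad
{\rm supp}\,\hat G\subset\{|\xi|\le R'\}.
\end{equation}
Write $w=c+v$, let $M_0$ be dyadic with $R\le M_0<2R$, and decompose
$$
Fw=G+\sum_{M>M_0}G_M,\qquad G=F\,(c+P_{\le M_0}v),\qquad G_M=F\,P_Mv .
$$

The function $G$ has frequencies in $|\xi|\le5R$, and
$\|G\|_p\le C\|F\|_p\|w\|_\infty$. Besides the free estimate we have, by
\eqref{bern} and unitarity,
$$
\|e^{i\sigma\Delta}G\|_q\le CR^{\frac d2-\frac dq}\|G\|_2\le
CR^{2\gamma}\|G\|_p .
$$
Hence $\|e^{i\sigma\Delta}G\|_q\le CR^{2\gamma}(1+R^2\sigma)^{-\gamma}\|G\|_p$.
By \eqref{band}, $e^{i\sigma\Delta}G$ obeys the required bound.

The function $G_M$ has frequencies in $|\xi|\le3M$. We estimate it in two
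ways. Let $1/r=1/p-1/q$. Then $\|F\|_r\le CR^{d/q}\|F\|_p$ by \eqref{bern}.
The free estimate and H\"older's inequality give
\begin{equation}\label{long}
\|e^{i\sigma\Delta}G_M\|_q\le C\sigma^{-\gamma}\|F\|_r\|P_Mv\|_q
\le CR^{d/p}\|F\|_p(R^2\sigma)^{-\gamma}\|P_Mv\|_q .
\end{equation}
Next we use the identity behind the cancellation lemma of \cite{JSS}:
$$
e^{i\sigma\Delta}(e^{ik\cdot x}\phi)(x)=e^{ik\cdot x-i\sigma|k|^2}
(e^{i\sigma\Delta}\phi)(x-2\sigma k).
$$
We expand $F$ in plane waves. By the H\"older and Hausdorff--Young
inequalities, $\|\hat F\|_1\le CR^{d/p}\|F\|_p$. Therefore
\begin{equation}\label{short}
\|e^{i\sigma\Delta}G_M\|_q\le CR^{d/p}\|F\|_p\|P_Me^{i\sigma\Delta}v\|_q .
\end{equation}
Use \eqref{long} if $R^2\sigma\ge1$, and \eqref{short} otherwise. By
\eqref{band},
$$
\sum_{M>M_0}\|e^{i\sigma\Delta}G_M\|_Y\le
C\frac{R^{d/p}\|F\|_p}{(1+R^2\sigma)^\gamma}
\big(\|w\|_Y+\|e^{i\sigma\Delta}w\|_Y\big).
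$$
The bracket is at most $2\|w\|_Z$. $\Box$

\subsection{Oscillatory integrals with H\"older amplitudes}

\begin{lemma}\label{le:abel}
Let $I$ be a compact interval and $\delta>0$. Let $m(\tau)$, $\tau\in I$, be a
strongly continuous family of operators on a Hilbert space. Assume that
$\|m(\tau)\|\le C_1$, and that $\|\int_{I'}m\,d\tau\|\le C_1\delta$ for all
subintervals $I'$. If $\|h(\tau)\|\le A_0$ and
$\|h(\tau)-h(\tau')\|\le A_1|\tau-\tau'|^\beta$ on $I$, then
$$
\left\|\int_Im(\tau)h(\tau)\,d\tau\right\|\le
C_1\big(\delta A_0+2|I|\delta^\beta A_1\big).
$$
\end{lemma}

\noindent\textbf{Proof of Lemma \ref{le:abel}} Extend $h$ as a constant to the
right of $I$, and put $h_\delta(\tau)=\delta^{-1}\int_\tau^{\tau+\delta}h$.
Then $\|h-h_\delta\|\le A_1\delta^\beta$ and
$\|h_\delta'\|\le A_1\delta^{\beta-1}$. Estimate $\int m(h-h_\delta)$
directly, and integrate $\int mh_\delta$ by parts. $\Box$

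\medskip

By van der Corput's lemma, the hypothesis on $m$ holds for $m=we^{i\Phi}$ when
$w$ is bounded and of bounded variation, $\Phi'$ is monotone, and
$|\Phi'|\ge c/\delta$. It also holds for multiplication by such a function
that depends on a parameter $z$, if the bounds are uniform in $z$.

\medskip

\noindent\textbf{Proof of Lemma \ref{le:osc}} $(a)$ The two signs are related
by complex conjugation. Let $\lambda$ run over $2^{-j}T$, $j\ge1$. By Fubini's
theorem on each interval $[\lambda,2\lambda]$, it suffices to show that
\begin{equation}\label{goal}
\sum_\lambda\left|\int_\lambda^{2\lambda}\la h(\tau),K(\tau,\cdot-y)\ra\,d\tau
\right|\le CT^{-1/2}
\end{equation}
uniformly in $y$. Fix $\lambda$. By the Cauchy--Schwarz inequality, the region
$|z-y|\le\sqrt\lambda$ contributes at most $C\lambda^{1/4}$.

The rest of $B$ is covered by the shells $b<|z-y|\le2b$, where
$b=2^k\sqrt\lambda$, $k\ge0$. Each shell meets $B$ in a set of measure at most
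$C\min(b,1)^3$. On it the phase $|z-y|^2/4\tau$ has a monotone derivative of
modulus at least $b^2/(16\lambda^2)$. Apply Lemma \ref{le:abel} in $L^2$ of
this set, with $\delta=\lambda^2/b^2$, and then the Cauchy--Schwarz inequality
in $z$. The shell contributes at most
$$
C\min(b,1)^{3/2}\left(\lambda^{1/2}b^{-2}
+\lambda^{-1/2}(\lambda/T)^{2\beta}b^{-2\beta}\right).
$$
Summing over $b$ gives
$C\big(\lambda^{1/4}+\lambda^{-1/2}(\lambda/T)^{2\beta}\big)$. Since
$2\beta>1/2$, the sum over $\lambda$ gives \eqref{goal}.

$(b)$ Let $\lambda$ run over $2^{-j}\min(1,t/2)$, $j\ge1$. Fix $x,y\in\R^3$
and $z\in B$, and put $a=|x-z|$, $b=|z-y|$. We may assume $b>0$. Up to a
constant factor,
$\int_\lambda^{2\lambda}K(t-\tau,x-z)V(\tau,z)K(\tau,z-y)\,d\tau$ equals
$t^{-3/2}Q_\lambda$, where
$$
Q_\lambda=\lambda^{-3/2}\int_\lambda^{2\lambda}
\Big(\frac\lambda\tau\cdot\frac t{t-\tau}\Big)^{3/2}e^{i\Phi(\tau)}V(\tau,z)
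\,d\tau,\qquad\Phi(\tau)=\frac{b^2}{4\tau}+\frac{a^2}{4(t-\tau)} .
$$
It suffices to prove
\begin{equation}\label{goal2}
\sum_\lambda|Q_\lambda|\le C(b^{-1}+b^{-2\beta}),
\end{equation}
because the right hand side is integrable over $z\in B$, uniformly in $y$.

The trivial bound $|Q_\lambda|\le C\lambda^{-1/2}$ takes care of
$\lambda\ge b^2$. Let $\lambda<b^2$. On $[\lambda,2\lambda]$ we have
$$
\Phi'(\tau)=-\frac{b^2}{4\tau^2}\left(1-\frac{a^2\tau^2}{b^2(t-\tau)^2}\right),
\qquad\Phi''(\tau)\ge\frac{b^2}{16\lambda^3}.
$$
Recall that $t/2\le t-\tau\le t$. So for all but a bounded number of
$\lambda$, the bracket has modulus at least $1/2$ on the whole interval. For
these $\lambda$, Lemma \ref{le:abel} with $\delta=\lambda^2/b^2$ gives
$$
|Q_\lambda|\le C\big(\lambda^{1/2}b^{-2}+\lambda^{2\beta-1/2}b^{-2\beta}\big).
$$
The sum over $\lambda\le\min(b^2,1)$ is bounded as in \eqref{goal2}.

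For each remaining $\lambda$, let $\tau_0$ minimize $|\Phi'|$ on
$[\lambda,2\lambda]$, and put $\ell_0=\lambda^{3/2}/b<\lambda$. Then
$|\Phi'(\tau)|\ge|\tau-\tau_0|/(16\ell_0^2)$. The set $|\tau-\tau_0|\le\ell_0$
contributes at most $C\lambda^{-3/2}\ell_0=C/b$. On the sets
$\ell<|\tau-\tau_0|\le2\ell$, where $\ell=2^k\ell_0\le\lambda$ and $k\ge0$, we
apply Lemma \ref{le:abel} with $\delta=\ell_0^2/\ell$. They contribute at most
$$
C\lambda^{-3/2}\sum_\ell\Big(\frac{\ell_0^2}\ell
+\ell^{1-\beta}\ell_0^{2\beta}\Big)
\le C\big(b^{-1}+\lambda^{2\beta-1/2}b^{-2\beta}\big).
$$
Since $\lambda\le1$ and $\beta>1/4$, this proves \eqref{goal2}. $\Box$

\subsection{Weighted H\"older potentials}

\noindent\textbf{Proof of Proposition \ref{pr:holder}} Because
$d/p_*=(d+2)/2$, we can choose $1<p<p_*$ with
$$2<\frac dp<\min(\alpha+2,\rho).$$
Then $\la x\ra^{-\rho}\in L^p\cap L^{d/2}$. Hence $V(t)\in L^{d/2}$, and
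$\|P_NV(t)\|_p\le C\|V\|_{\alpha,\rho}$ for all $N$.

Let $m$ be the integer part of $\alpha$. The difference between $V(t,x-z)$ and
its Taylor polynomial of degree $m$ at $x$ is at most
$C|z|^\alpha\la z\ra^\rho\la x\ra^{-\rho}\|V\|_{\alpha,\rho}$. The kernel of
$P_N$ is a rescaled Schwartz function, all of whose moments vanish. So for
$N\ge1$
$$|P_NV(t,x)|\le CN^{-\alpha}\la x\ra^{-\rho}\|V\|_{\alpha,\rho}.$$
Therefore
$$
\|V\|_{X_p}\le C\|V\|_{\alpha,\rho}\sum_NN^{\frac dp-2}\min(1,N^{-\alpha})
\le C\|V\|_{\alpha,\rho}.
$$
Finally choose $d/p<\rho'<\rho$. The same estimate with $\rho'$ in place of
$\rho$ gives, for $R\ge1$,
$$
\|(1-\zeta(x/R))V\|_{X_p}\le C\|(1-\zeta(x/R))V\|_{\alpha,\rho'}
\le CR^{\rho'-\rho}\|V\|_{\alpha,\rho}.
$$
Thus the bounded potentials $\zeta(x/R)V$ converge to $V$ in $X_p$ as
$R\to\infty$, which is (H2). $\Box$

\end{document}
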